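# Petrovsky's bound on the real zeros of nonnegative ternary forms is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ we construct a nonnegative ternary form of degree $2k$ with exactly $\frac32k(k-1)+1$ real projective zeros. By Petrovsky's inequality, this is the largest possible finite number. We also find the maximum for each genus, in the plane and on Hirzebruch surfaces, and the asymptotic maximum on every smooth projective surface with a real point. As an application, we determine the Carathéodory number of the cone of sums of $2k$-th powers of real ternary linear forms for all $k\ge4$.

## 1. Introduction

Let $\delta(k)$ be the largest number of real points of a real plane projective curve of degree $2k$ with finite real part. Equivalently, it is the largest finite number of zeros in $\mathbb{RP}^2$ of a nonnegative ternary form of degree $2k$. This is the number $B_{3,2k}$ of Choi, Lam and Reznick [CLR].

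Let $\delta_g(k)$ be the same maximum over reduced curves of geometric genus $g$, where $2-2g$ is the Euler characteristic of the normalization. Determining $\delta(k)$ and $\delta_g(k)$ is Problem 1.1 of Brugallé, Degtyarev, Itenberg and Mangolte [BDIM].

### Previous results

Petrovsky's inequality [P] of 1938 gives
$$\delta(k)\le N_k:=\tfrac32k(k-1)+1 .$$
In 1980, Choi, Lam and Reznick obtained $\delta(k)\gtrsim\frac{10}9k^2$. To my knowledge, the best later results are those of [BDIM]:

- $\delta(k)\gtrsim\frac43k^2$;
- $\delta_g(k)\le k^2+g+1$, with equality for $0\le g\le k-3$.

The exact value of $\delta(k)$ was known only for $k\le4$. The next cases stood as follows.

| $k$ | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|
| lower bound in [BDIM] | 30 | 45 | 59 | 78 | 98 | 123 |
| $N_k$ | 31 | 46 | 64 | 85 | 109 | 136 |

### New results

We solve both parts of the problem.

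**Theorem 1.** *For every $k\ge1$,*
$$\delta(k)=\tfrac32k(k-1)+1 .$$
*For every $g$ with $-1\le g\le(k-1)(2k-1)$,*
$$\delta_g(k)=\min\{\,k^2+g+1,\ (k-1)(2k-1)-g\,\}.$$

The proof also covers Hirzebruch surfaces. Let $(X,L)$ be one of the following, with its standard real structure:

- $X=\mathbb P^2$ and $L=\mathcal O(k)$, with $k\ge1$;
- $X=\Sigma_n$ and $L$ of bidegree $(a,b)$, with $a,b\ge1$. Thus $L$ is $a$ times a section of square $n$ plus $b$ times a fibre.

Put $d=L\cdot L$, and let $\gamma=\frac12L\cdot(L+K_X)+1$ be the arithmetic genus of $L$. The curves in $|2L|$ have arithmetic genus $d+2\gamma-1$.

**Theorem 2.** *Let $-1\le g\le d+2\gamma-1$. The largest number of real points of a reduced real curve in $|2L|$ of geometric genus $g$ with finite real part is*
$$\min\{\,d+g+1,\ d+2\gamma-1-g\,\}.$$
*It is attained by a nodal curve defined by a nonnegative section. The maximum over all genera is $d+\gamma$.*

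So the upper bounds of [BDIM] for these surfaces are attained for every ample $L$. The constant $\frac32$ turns out to be universal.

**Theorem 3.** *Let $X$ be any smooth connected real projective surface with $\mathbb RX\neq\emptyset$, and let $L$ be a very ample real line bundle. The largest finite number of real zeros of a nonnegative section of $L^{2k}$ is $\frac32k^2\,(L\cdot L)+O(k)$.*

Finally, let $\mathcal C(k)$ be the least $N$ such that every sum of $2k$-th powers of real linear forms in three variables is a sum of at most $N$ such powers. This is the Carathéodory number of the truncated moment problem of degree $2k$ on $\mathbb{RP}^2$.

The values $\mathcal C(k)=3,6,11$ for $k=1,2,3$ are known [Re, Ku]. Upper bounds of the form $\frac32k^2+O(k)$ were derived from Petrovsky's inequality in [RS, dDS]. The lower bound in [dDK] is $k^2$, and the curves of [BDIM] raise it to about $\frac43k^2$.

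**Theorem 4.** *For every $k\ge4$, $\ \mathcal C(k)=\frac32k(k-1)+1$.*

### The idea

Write $N_k=k^2+\frac12(k-1)(k-2)$. Take a rational curve $B=0$ of degree $k$ whose $\frac12(k-1)(k-2)$ nodes are all solitary. Suppose that a form $G$ of degree $2k$ is nonnegative on the real branch, has $k^2$ double zeros there, and is *negative* at every node. Consider
$$F=(B+\eta A)^2+\eta^2G,\qquad 0<\eta\ll1 .$$
After a small correction, each double zero of $G$ gives a zero of $F$. Near a node we have $B=r^2$ and $G\approx-\beta^2$. If $A\approx\beta$ there, then $F\approx r^2(r^2+2\eta\beta)$, so each node gives one more zero.

The main task is to find $G$. We take $G=R^2$ on the normalization, where $R$ has only real zeros and takes purely imaginary values at the nodes. We can write $R$ down explicitly once the preimages of the nodes lie close to widely separated concentric circles.

Perturbing a square goes back to Hilbert. For sextics, the role of 2-torsion classes on a cubic is studied in [KS]. Rational curves with only solitary nodes are familiar from the theory of Harnack curves [KO]. The local model in Section 2 is the Chebyshev curve used in patchworking [Sh].

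## 2. A rational curve with nodes near circles

In Sections 2–5, $(X,L)$ is as in Theorem 2. For the plane, put $(a,b,n)=(k,0,1)$. In all cases
$$\gamma=\sum_{j=1}^{a-1}(h_j-1),\qquad h_j:=b+nj .$$

Let $D$ be the toric boundary of $X$. On $\Sigma_n$, choose torus coordinates $(x,y)$ whose orders along the four components of $D$ are
$$(1,0),\quad(-1,n),\quad(0,1),\quad(0,-1).\tag{1}$$
On $\mathbb P^2$, take $x=X_1/X_0$ and $y=X_0/X_2$. Then (1) holds with the third vector omitted.

For a large real number $\lambda$, put
$$P(t)=\prod_{r=1}^a\Big(1+\frac t{\lambda^{2r-1}}\Big),\qquad P_0(t)=\prod_{r=1}^b(t-r),\qquad P_\infty(t)=\prod_{r=1}^{b+na}\Big(1-\frac t{r\lambda^{2a}}\Big).$$
Define a real map $\varphi:\mathbb P^1\to X$ by
$$x=\frac{P(t)}{P(-t)},\qquad y=\frac{P_0(t)\,P(-t)^n}{P_\infty(t)} .$$
In the plane, this is $\varphi(t)=[P(-t):P(t):P_\infty(t)]$.

The roots of $P(t)$, $P(-t)$, $P_0$ and $P_\infty$ are real and pairwise distinct. At these roots, $(x,y)$ has the respective orders (1). All other points, including $\infty$, map into the torus. Hence $\varphi^*D$ is the reduced divisor formed by these roots. Comparing intersection numbers with the components of $D$ shows that $\varphi_*[\mathbb P^1]$ is the class of $L$.

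**Lemma 5.** *For large $\lambda$, the map $\varphi$ is birational onto a curve $\Gamma\in|L|$. The singular points of $\Gamma$ are $\gamma$ solitary nodes in the torus. Their preimages in the upper half-plane are*
$$p_{j,l}=\lambda^{2j}\big(e^{\pi il/h_j}+o(1)\big),\qquad 1\le j\le a-1,\quad 1\le l\le h_j-1 .$$

*Proof.* At the root $-\lambda^{2r-1}$ of $P$, the value $|y|$ has order of magnitude $\lambda^{(2r-1)b+nr(r-1)}$. The exponent increases strictly with $r$. So the $a$ simple points of the pull-back of the first component of $D$ have distinct images. Therefore $\varphi$ is birational onto its image.

Fix $1\le j\le a-1$ and put $t=\lambda^{2j}s$. Locally uniformly in $s\in\mathbb C^*$,
$$P(t)=\lambda^{j^2}s^j\big(1+\lambda^{-1}(s+s^{-1})+O(\lambda^{-2})\big).$$
Consequently, as $\lambda\to\infty$,
$$\tfrac\lambda2\big((-1)^jx-1\big)\to s+s^{-1},\qquad (-1)^{nj}\lambda^{-2jb-nj^2}\,y\to s^{h_j}.\tag{2}$$

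For $s=re^{i\theta}$ with $0<\theta<\pi$, the imaginary parts of these limits are $(r-r^{-1})\sin\theta$ and $r^{h_j}\sin h_j\theta$. They have nondegenerate common zeros at $r=1$, $\theta=\pi l/h_j$. These zeros persist for large $\lambda$. We obtain points $p_{j,l}$ as stated, such that $\varphi(p_{j,l})=\varphi(\bar p_{j,l})$ is a real point of the torus.

By (2), these $\gamma$ images are distinct: $|y|$ separates different $j$, and $x$ separates different $l$ for the same $j$. Each has at least two branches. Since $\Gamma$ is irreducible of arithmetic genus $\gamma$, they are all nodes and there are no other singular points. The two branches of each node are conjugate, so the nodes are solitary. ∎

Let $B$ be a real section of $L$ defining $\Gamma$. The real part of $\Gamma$ is the disjoint union of the circle $\varphi(\mathbb{RP}^1)$ and the nodes.

## 3. The section $R$

**Lemma 6.** *Let $\lambda$ be large, and let $S$ be any set of nodes of $\Gamma$. There is a real section $R$ of $\varphi^*L$, with only simple zeros, such that:*

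1. *the non-real zeros of $R$ are exactly the preimages of the nodes outside $S$;*
2. *at each preimage of a node in $S$, the value of $R$ is nonzero and purely imaginary, in a real trivialization of $L$ at that node.*

*Proof.* Let $m=|S|$. We identify each node with its preimage $p$ in the upper half-plane. Put $t_0=-\lambda$ and $t_\infty=\lambda^{2a}$. Both are points of $\varphi^*D$.

We first construct a real meromorphic 1-form $\omega$ on $\mathbb P^1$ with two properties.

- **(a)** Its poles are $t_0$, $t_\infty$ and the points $p,\bar p$ for $p\in S$. They are simple, with real residues.
- **(b)** Its zeros are real, simple and disjoint from $\varphi^*D$.

Let $S_j$ be the set of points $p_{j,l}$ that belong to $S$, and let $m_j=|S_j|$. For $p=p_{j,l}$, write $\zeta_p=e^{\pi il/h_j}$. If $m_j>0$, define
$$w_j(s)=(s-s^{-1})\,\frac{\prod_{r=1}^{m_j-1}(s+s^{-1}-2-r)}{\prod_{p\in S_j}(s+s^{-1}-\zeta_p-\bar\zeta_p)} .$$
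This function has $2m_j$ simple real zeros: the points $\pm1$, and two positive solutions of each equation $s+s^{-1}=2+r$.

Expand the quotient in partial fractions with respect to $s+s^{-1}$. This gives
$$w_j(s)=\sum_{p\in S_j}c_p\,\frac{s-s^{-1}}{s+s^{-1}-\zeta_p-\bar\zeta_p}=-1+\sum_{p\in S_j}c_p\Big(\frac s{s-\zeta_p}+\frac s{s-\bar\zeta_p}\Big).$$
Here the $c_p$ are real, nonzero and independent of $\lambda$, and $\sum_{p\in S_j}c_p=1$.

Let $j_1<\dots<j_e$ be the indices with $m_j>0$, allowing $e=0$. Put
$$\omega=\left[-\frac1{t-t_0}+\sum_{\nu=1}^e(-1)^{\nu-1}\sum_{p\in S_{j_\nu}}c_p\Big(\frac1{t-p}+\frac1{t-\bar p}\Big)+\frac{(-1)^e}{t-t_\infty}\right]dt .$$
The residues sum to zero, so $\omega$ is regular at $\infty$. This proves (a). It also shows that $\omega$ has exactly $2m$ zeros, counted with multiplicity.

Now put $t=\lambda^{2j_\nu}s$ and let $\lambda\to\infty$. The function $t/(t-z)$ tends to $1$ for poles $z$ at smaller scales, and to $0$ for poles at larger scales. Therefore
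$$t\,\frac{\omega}{dt}\ \longrightarrow\ -1+2\sum_{\mu<\nu}(-1)^{\mu-1}+(-1)^{\nu-1}\big(w_{j_\nu}(s)+1\big)=(-1)^{\nu-1}w_{j_\nu}(s),$$
locally uniformly in $\mathbb C^*$ away from the poles of $w_{j_\nu}$.

So $\omega$ has $2m_j$ simple real zeros of order of magnitude $\lambda^{2j}$, for each $j$. These account for all $2m$ zeros. The points of $\varphi^*D$ have absolute value at most $b$, or an odd power of $\lambda$, or at least $\lambda^{2a}$. This proves (b).

The 2-form $\Omega=dx\wedge dy/(xy)$ has divisor $-D$. Let $\rho$ be the Poincaré residue of $\Omega/B$, pulled back to $\mathbb P^1$. It is a real meromorphic 1-form with values in $\varphi^*L^{-1}$.

Near a node, choose real coordinates and a real trivialization of $L$ with $B=u^2+v^2$. Write $\Omega=\kappa\,du\wedge dv$, where $\kappa(0)\in\mathbb R^*$. Up to sign, $\rho=\kappa\,du/(2v)$. On each branch $v=\pm iu$, this has a simple pole with purely imaginary residue. Thus
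$$\operatorname{div}\rho=-\varphi^*D-\sum_{\text{all nodes}}(p+\bar p).$$

Put $R=\omega/\rho$. It is a real meromorphic section of $\varphi^*L$, and
$$\operatorname{div}R=(\text{zeros of }\omega)+(\varphi^*D-t_0-t_\infty)+\sum_{p\notin S}(p+\bar p).$$
By (b), this divisor is effective and reduced, and assertion 1 holds. Over a node in $S$, the value of $R$ is a nonzero real residue divided by a nonzero imaginary residue. This proves assertion 2. ∎

From now on $\lambda$ is fixed.

## 4. Perturbing the double curve

**Proposition 7.** *For every $0\le m\le\gamma$ there is a nonnegative real section $F$ of $L^2$ such that:*

1. *$F$ has exactly $d+m$ real zeros, all nondegenerate;*
2. *the curve $F=0$ is reduced and has at least $2(\gamma-m)$ non-real nodes;*
3. *the evaluations at the real zeros of $F$ are linearly independent on $H^0(X,L^2)$.*

*Proof.* Choose a set $S$ of $m$ nodes, and take $R$ from Lemma 6. We distinguish three types of *special points* in $\mathbb RX$.

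- **Type I:** the images of the $d-2(\gamma-m)$ real zeros of $R$.
- **Type II:** the $m$ nodes in $S$.
- **Type III:** the other $\gamma-m$ nodes.

For the equality $\delta(k)=N_k$, only $m=\gamma$ is needed, and type III does not occur.

At each special point, fix a real trivialization of $L$ and a small real analytic chart $(u,v)$ centred there. For type I, arrange that $B=v$ and that $R=u$ along $\Gamma$. For types II and III, arrange that $B=u^2+v^2$.

**Step 1: interpolation.** For $e=1,2$, the sections of $L^e|_\Gamma$ are the sections of $\varphi^*L^e\cong\mathcal O_{\mathbb P^1}(ed)$ with equal values at the two preimages of each node. They extend to $X$, because $H^1(X,\mathcal O_X)=H^1(X,L)=0$. Real sections have real extensions, by averaging with the conjugate.

Since $-K_X\cdot L\ge3$, we have $2\gamma<d$. Hermite interpolation on $\mathbb P^1$ therefore gives the following.

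- A real section of $L$ can take arbitrary real values at the nodes. This imposes $2\gamma\le d+1$ conditions on $\mathbb P^1$.
- A real section of $L^2$ can have arbitrary real values at the points of types I and II, together with arbitrary real 1-jets at the points of type III. Indeed, a 1-jet at a node is determined by its restrictions to the two branches, and the number of conditions is
$$d-2(\gamma-m)+2m+4(\gamma-m)=d+2\gamma\le2d+1 .$$

By Lemma 6, $R^2$ takes the same real value at the two preimages of each node. So there is a real section $G_0$ of $L^2$ with $\varphi^*G_0=R^2$. It is positive on $\varphi(\mathbb{RP}^1)$ away from the points of type I. At a point $q$ of type II, we have $G_0(q)=-\beta_q^2$ with $\beta_q>0$.

At a point of type III, $G_0$ has zero 1-jet. The linear terms of $R$ along the branches $v=\pm iu$ are nonzero and conjugate, so they are the restrictions of a nonzero real linear form $\ell$. Hence the quadratic part of $G_0$ is $\ell^2+\mu(u^2+v^2)$ for some $\mu\in\mathbb R$.

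Choose a real section $A_0$ of $L$ with $A_0(q)=\beta_q$ for type II and $A_0(q)=0$ for type III.

**Step 2: the family.** We use real parameters $\tau=(\tau',\tau'')$. The vector $\tau'$ has one coordinate $\tau'_q$ for each point of type I or II. The vector $\tau''$ consists of two numbers $\alpha_q,\kappa_q$ and a linear form $\xi_q(u,v)$ for each point of type III.

By Step 1, we can choose real sections $A_1$ of $L$ and $G_1,G_2,G_3$ of $L^2$ as follows.

- $G_1$ depends linearly on $\tau'$. It has value $\tau'_q$ at the points of types I and II, and zero 1-jet at those of type III.
- $A_1,G_2,G_3$ depend linearly on $\tau''$. At each point $q$ of type III,
$$A_1(q)=\alpha_q,\qquad G_2(q)=0,\qquad dG_2(q)=\xi_q,\qquad G_3(q)=\kappa_q .$$

For small $\varepsilon>0$, put $\eta=\varepsilon^2$ and
$$A=A_0+\eta A_1,\qquad G=G_0+G_1+\eta G_2+\eta^2G_3,\qquad F=(B+\eta A)^2+\eta^2G .$$
At a special point $q$ of type I, II or III, define the rescaled function $E_q$ to be, respectively,
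$$\eta^{-2}F(U,\eta V),\qquad \eta^{-2}F(\varepsilon U,\varepsilon V),\qquad \eta^{-4}F(\eta U,\eta V).$$
Each $E_q$ extends analytically to $\varepsilon=0$.

**Step 3: the limits.** Write $Q=U^2+V^2$ and set $\varepsilon=0$.

*Type I.* Here
$$E_q=(V+A_0(U,0))^2+U^2+G_1(U,0).$$
For $\tau'=0$ this is nonnegative. It has a single real zero, which is nondegenerate and has $U=0$.

*Type II.* Here
$$E_q=(Q+\beta_q)^2-\beta_q^2+\tau'_q=Q(Q+2\beta_q)+\tau'_q .$$
For $\tau'=0$ this is again nonnegative, with a single nondegenerate real zero.

*Type III.* Let $M$ be the linear part of $A_0$ at $q$. For $\tau'=0$,
$$E_q=(Q+M+\alpha_q)^2+\ell^2+\mu Q+\xi_q+\kappa_q .$$
Put $W=\operatorname{span}_{\mathbb R}(1,U,V,Q)$. Expanding the square shows that $(\alpha_q,\xi_q,\kappa_q)\mapsto E_q$ is a diffeomorphism onto the affine space $(Q+M)^2+\ell^2+W$.

The space $W$ is invariant under Euclidean motions. Move the origin to the minimum of $Q+M$, and rotate so that the linear part of $\ell$ is $2cU$ with $c>0$. In the new coordinates, our affine space is $Q^2+4c^2U^2+W$. It contains
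$$(Q-c^2)^2+4c^2U^2=\big(U^2+(V-c)^2\big)\big(U^2+(V+c)^2\big).\tag{3}$$
This polynomial is nonnegative. Its zero curve has four affine nodes: the two real zeros $(0,\pm c)$ and the conjugate points $(\pm ic,0)$. Evaluation at these nodes is an isomorphism $W\to\mathbb R^2\oplus\mathbb C$, because $Q=c^2$ at the real nodes and $Q=-c^2$ at the others.

Let $\tau^0=(0,\tau'')$ be the parameter for which every limit of type III equals (3).

**Step 4: keeping the nodes.** Each node found in Step 3 continues to a nondegenerate critical point of $E_q$, depending analytically on $(\varepsilon,\tau)$ near $(0,\tau^0)$. Let $\Phi(\varepsilon,\tau)$ be the vector of critical values, with each conjugate pair recorded as one complex number. Then $\Phi(0,\tau^0)=0$, and $\Phi$ has as many real components as $\tau$.

The derivative of a critical value with respect to a parameter is the corresponding partial derivative of $E_q$ at the critical point. At $\varepsilon=0$, the critical values of types I and II do not depend on $\tau''$, and their derivative with respect to $\tau'$ at $\tau^0$ is the identity. The derivative of the type III critical values with respect to $\tau''$ is invertible by Step 3. So $\partial\Phi/\partial\tau$ is block triangular and invertible at $(0,\tau^0)$.

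The implicit function theorem gives $\tau(\varepsilon)\to\tau^0$ with $\Phi(\varepsilon,\tau(\varepsilon))=0$. Use these parameters. For small $\varepsilon>0$, the curve $F=0$ then has $2(\gamma-m)$ non-real nodes, and $F$ has
$$\big(d-2(\gamma-m)\big)+m+2(\gamma-m)=d+m$$
real zeros that are nondegenerate local minima.

The matrix $\partial\Phi/\partial\tau$ remains invertible for small $\varepsilon>0$. Up to nonzero factors, its rows are the values of the sections $\partial F/\partial\tau_i$ at the nodes. This gives the independence in assertion 3.

**Step 5: positivity elsewhere.** As $\varepsilon\to0$, we have $A\to A_0$ and $G\to G_0$.

Consider first the compact complement in $\mathbb RX$ of the special charts. On this set, $G_0>0$ wherever $B=0$. Near $\{B=0\}$ we therefore have $F\ge\eta^2G>0$. Away from $\{B=0\}$ we have $F\to B^2>0$.

In a chart of type I or II, $A$ and $G$ are uniformly bounded. So $F>0$ wherever $|B|\ge K\eta$, for a large constant $K$.

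In a chart of type III, put $r^2=u^2+v^2$. Then $A=O(r+\eta)$ and $G=O((r+\eta)^2)$. Since $B=r^2$, we have $F>0$ wherever $r\ge K\eta$, for a large constant $K$.

What remains of each chart is a fixed bounded region in the rescaled coordinates. On its closure, $E_q$ converges in $C^2$ to the nonnegative limit from Step 3. Thus $E_q$ is positive outside small discs about the real zeros of that limit. On each disc it is strictly convex and has a critical point with value $0$. Hence $F\ge0$, and its only real zeros are those of Step 4.

**Step 6: reducedness.** Choose a smooth very ample curve $H\subset X$ meeting $\Gamma$ transversally at smooth points where $G_0\neq0$. Near each intersection point $z$, use $w=B/\eta$ as a coordinate on $H$. Then
$$\eta^{-2}F\to(w+A_0(z))^2+G_0(z),$$
which has two simple roots. This accounts for all $2L\cdot H$ zeros of $F|_H$, so they are all simple. Every component of $F=0$ meets $H$, so the curve is reduced. ∎

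## 5. Proofs of Theorems 1 and 2

Let $C\in|2L|$ be a reduced real curve of geometric genus $g$ with finite real part. By [BDIM, Theorems 4.1 and 5.1],
$$|\mathbb RC|\le d+g+1.\tag{4}$$
Every real point of $C$ is singular, so the genus formula gives
$$|\mathbb RC|\le d+2\gamma-1-g.\tag{5}$$
Adding (4) and (5) gives $|\mathbb RC|\le d+\gamma$.

Now let $C$ be the curve from Proposition 7. Counting its known nodes gives
$$g\le(d+2\gamma-1)-(d+m)-2(\gamma-m)=m-1 .$$
On the other hand, (4) gives $g\ge m-1$. So $g=m-1$, and $C$ has no further singular points. Thus (4) is attained by a nodal curve for every $-1\le g\le\gamma-1$.

For larger $g$, start with $m=\gamma$. The singular points of $C$ are then exactly its $d+\gamma$ real nodes. For fixed small $\varepsilon>0$, the map $\tau\mapsto\Phi(\varepsilon,\tau)$ is a local diffeomorphism. Perturb $\tau$ so that $j$ critical values become positive and the others stay zero.

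The new section is nonnegative. Its real zeros, and also its singular points, are exactly the $d+\gamma-j$ remaining nodes. Its genus is $\gamma-1+j$, so (5) is attained for all $0\le j\le d+\gamma$. This proves Theorem 2.

In the plane, $d=k^2$ and $\gamma=\frac12(k-1)(k-2)$. Hence $d+\gamma=N_k$ and $d+2\gamma-1=(k-1)(2k-1)$. A non-reduced curve has the same real points as its reduction, which has smaller degree, so it also satisfies Petrovsky's bound. Theorem 1 follows. ∎

## 6. Proof of Theorem 3

Put $d=L\cdot L$.

*Lower bound.* We use a result of di Dio and Kummer [dDK, Lemma 4.2], based on a theorem of Scheiderer. For large $e$, there are real sections $f_1,f_2$ of $L^e$ whose common zero set consists of $e^2d$ distinct real points.

Fix such an $e$, and choose a real section $f_0$ of $L^e$ vanishing at none of these points. Then $\pi=[f_0:f_1:f_2]$ is a finite real morphism $X\to\mathbb P^2$ of degree $e^2d$, unramified over $[1:0:0]$. Every real point near $[1:0:0]$ therefore has $e^2d$ real preimages.

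Let $j=\lfloor k/e\rfloor$, and take a nonnegative form $F$ of degree $2j$ with $N_j$ zeros. After a real projective transformation, all these zeros are close to $[1:0:0]$. Multiply $F(f_0,f_1,f_2)$ by a section of $L^{2(k-ej)}$ that is positive on $\mathbb RX$. The product is nonnegative and has exactly
$$e^2d\,N_j=\tfrac32dk^2+O(k)$$
real zeros.

*Upper bound.* This is the classical double cover argument; compare [BDIM, §2]. Let $f\ge0$ be a section of $L^{2k}$ with exactly $N$ real zeros. Choose a section $f_+$ of $L^{2k}$ that is positive on $\mathbb RX$ and has a smooth zero curve.

For small $\varepsilon>0$, the double cover $Y$ given by $w^2=\varepsilon f_+-f$ is smooth. The set $\{f\le\varepsilon f_+\}\subset\mathbb RX$ deformation retracts onto the zeros of $f$, so $\chi(\mathbb RY)=2N$.

The double cover formulas and Kodaira vanishing give
$$\chi(Y)=4dk^2+O(k),\qquad \chi(\mathcal O_Y)=\tfrac12dk^2+O(k),\qquad h^{0,1}(Y)=h^{0,1}(X).$$
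Hence $h^{1,1}(Y)=3dk^2+O(k)$. Comessatti's inequality $\chi(\mathbb RY)\le h^{1,1}(Y)$ completes the proof. ∎

## 7. Proof of Theorem 4

Regard forms of degree $2k$ as functions on $\mathbb{RP}^2=S^2/\pm1$, and let $e_z$ denote evaluation at $z$. For a closed set $Z\subset\mathbb{RP}^2$, let $\mathcal M(Z)$ be the convex cone generated by the $e_z$ with $z\in Z$. It is closed and pointed, because every $e_z$ takes the value $1$ on $(X_0^2+X_1^2+X_2^2)^k$.

Put $\mathcal M=\mathcal M(\mathbb{RP}^2)$. For $\Lambda\in\mathcal M$, let $c(\Lambda)$ be the least number of points, called atoms, in a representation $\Lambda=\sum c_ie_{z_i}$ with all $c_i>0$. The apolar pairing identifies $e_z$ with the $2k$-th power of the linear form with coefficient vector $z$. So $\mathcal C(k)=\max_\Lambda c(\Lambda)$.

### The lower bound

Take $F$ from Proposition 7 with $N_k$ zeros $z_i$, and put $\Lambda=\sum e_{z_i}$. Since $\Lambda(F)=0$, every representation of $\Lambda$ has its atoms among the $z_i$. The $e_{z_i}$ are linearly independent, so $c(\Lambda)=N_k$.

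### The upper bound

We use the device of subtracting a maximal point mass [dDS], together with a Bézout argument in the style of [RS].

**Lemma 8.** *Let $H$ be a square-free real form of degree $j$, with $1\le j\le k$ and real zero set $Z$. Then $c(\Lambda)\le jk+1$ for every $\Lambda\in\mathcal M(Z)$.*

*Proof.* We argue by induction on $j$, and may assume $Z\neq\emptyset$. Choose $z\in Z$, and subtract from $\Lambda$ the largest multiple of $e_z$ that leaves it in $\mathcal M(Z)$. The remainder $\Lambda'$ lies on the relative boundary of this cone. So $\Lambda'(f)=0$ for some form $f$ of degree $2k$ that is nonnegative and not identically zero on $Z$.

Write $H=H'H''$ with $H'=\gcd(H,f)$. Let $j'$ and $j''$ be the degrees of the factors, so that $j''\ge1$. Represent $\Lambda'$ with atoms in $Z$.

Each atom off $H'=0$ is a common zero of the coprime forms $f/H'$ and $H''$. It has intersection multiplicity at least $2$: either $H''=0$ is singular there, or $f$ has a local minimum along a smooth real branch. By Bézout's theorem, there are at most $j''(2k-j')/2$ such atoms.

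If $j'=0$, this gives $c(\Lambda)\le jk+1$. If $j'\ge1$, there are at most $j''k-1$ such atoms. Applying the induction hypothesis to the part of $\Lambda'$ supported on $H'=0$ gives
$$c(\Lambda)\le1+(j''k-1)+(j'k+1)=jk+1.\qquad∎$$

**Lemma 9.** *Let $k\ge4$ and $\Lambda\in\partial\mathcal M$. Then $c(\Lambda)\le N_k$. If equality holds, $\Lambda$ has a unique representation with distinct atoms.*

*Proof.* There is a nonzero form $f\ge0$ with $\Lambda(f)=0$. Write $f=h^2f'$, where $f'$ is square-free and nonnegative, and let $j=\deg h$. Every real zero of $f'$ is a singular point of a reduced curve. So $f'$ has finitely many real zeros, and hence at most $N_{k-j}$.

If $j\ge1$, Lemma 8 gives $c(\Lambda)\le jk+1+N_{k-j}$. This bound is convex in $j$. It equals $N_k-2k+4$ at $j=1$, and $k^2+2$ at $j=k$. Both numbers are less than $N_k$ for $k\ge4$.

If $j=0$, every representation is supported on the at most $N_k$ zeros of $f$. Two different representations would give a linear relation among the evaluations at these zeros. Moving the weights along that relation would remove an atom, giving $c(\Lambda)<N_k$. ∎

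Suppose now that $c(\Lambda)>N_k$. By Lemma 9, $\Lambda$ is an interior point of $\mathcal M$. For each $z\in\mathbb{RP}^2$, let
$$\Lambda_z=\Lambda-\mu(z)e_z$$
be the point where the ray from $\Lambda$ in direction $-e_z$ meets $\partial\mathcal M$. It depends continuously on $z$, since $\Lambda$ is interior to the convex set $\mathcal M$.

By Lemma 9 and our assumption, $c(\Lambda_z)=N_k$. So $\Lambda_z$ has a unique set $Z(z)$ of $N_k$ atoms. Moreover $z\notin Z(z)$, since otherwise $c(\Lambda)\le N_k$.

The set $Z(z)$ varies continuously with $z$. Indeed, if $z_i\to z$, the weights of $\Lambda_{z_i}$ are bounded. Any subsequential limit of these representations is a representation of $\Lambda_z$, and so is the unique one.

Thus $\{(z,w):w\in Z(z)\}$ is a finite covering space of $\mathbb{RP}^2$. Its pull-back to $S^2$ is trivial. One sheet gives a continuous map $S^2\to\mathbb{RP}^2$, which lifts to a map $w:S^2\to S^2$ with $w(z)\neq\pm z$ for all $z$. Then $z\times w(z)$ is a nowhere vanishing tangent vector field on $S^2$, which is impossible. (This last step is the fixed point property of $\mathbb{RP}^2$ for multivalued maps; compare [GG].) Theorem 4 follows. ∎

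**Consequence for cubature.** Riener and Schweighofer [RS] proved that every measure on $\mathbb R^2$ with finite moments up to degree $2k-1$ has a positive cubature rule of that degree with at most $N_k$ nodes. Place the points $z_i$ from our lower bound in an affine chart. The resulting measure needs $N_k$ nodes in degree $2k$. So their bound is asymptotically optimal: the worst-case number of nodes in degree $n$ is $\frac38n^2+O(n)$.
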